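\documentclass[a4paper]{amsart}
\usepackage{amsmath,amssymb,amsthm,enumerate}
\numberwithin{equation}{section}
\swapnumbers
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{rem}[thm]{Remark}
\newcommand{\R}{\mathbb R}
\newcommand{\Ss}{\mathbb S}
\newcommand{\ka}{\kappa}
\newcommand{\ga}{\gamma}
\newcommand{\lam}{\lambda}
\newcommand{\de}{\delta}
\newcommand{\e}{\epsilon}
\newcommand{\cL}{\mathcal L}
\newcommand{\cA}{\mathcal A}
\newcommand{\cT}{\mathcal T}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\dist}{dist}

\begin{document}

\title{Curvature flows of higher homogeneity in the sphere}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We study the contracting flow with speed $F^p$ of a strictly convex hypersurface in $\Ss^{n+1}$ and the expanding flow of its polar set. For a large class of curvature functions and an explicit interval of exponents $p>1$ we prove that the first flow shrinks to a point, that the second tends to an equator, and that both become round exponentially fast after rescaling. No pinching or symmetry is assumed. The result covers $H^p$ for $1<p\le 1+\frac2n$, in $\R^{n+1}$ as well. It also holds for the speeds $\sigma_k$, $2\le k\le n-1$, and for $p=1$ it requires no strict concavity.
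\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

Let $n\ge2$, and let $F\in C^\infty(\Gamma_+)$ be symmetric, strictly increasing in each argument and homogeneous of degree $1$, with $F(1,\dots,1)=1$. Throughout the paper its inverse $\tilde F(\ka_i)=1/F(\ka_i^{-1})$ is supposed to be concave. For $p\ge1$ we study the flows
\begin{equation}\label{con}
\dot x=-F^p\nu
\end{equation}
and
\begin{equation}\label{exp}
\dot x=\tilde F^{-p}\nu
\end{equation}
in $\Ss^{n+1}$, starting from a strictly convex hypersurface and from its polar set, respectively. Gerhardt \cite{G} obtained uniform estimates for the rescaled flows when $p=1$ and $F$ is concave. He proved that they become round if, in addition, $F$ is strictly concave or $F=\frac1nH$. Our main purpose is to prove roundness for $p>1$ and arbitrary strictly convex initial data.

The admissible exponents depend on the number
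\[
\lam=\lim_{\e\to0}F(\e,\dots,\e,1)\in[0,1].
\]
A convex $F$ has a concave inverse and satisfies $\lam\ge\frac1n$. We write $E_k=\binom nk^{-1}\sigma_k$ for the normalized elementary symmetric polynomials.

\begin{thm}\label{main}
Let $F$ be as above and assume one of the following conditions:
\begin{enumerate}[\upshape(a)]
\item $p=1$ and $F$ is concave;
\item $p>1$ and $(p-1)(2p+1)\le2\lam p^2$;
\item $F$ is convex and $1<p\le1+2\lam$;
\item $F=E_k^{1/k}$ and $p=k$, where $2\le k\le n-1$.
\end{enumerate}
Let $M_0\subset\Ss^{n+1}$ be any smooth, closed, connected, strictly convex hypersurface and $\tilde M_0$ its polar set. Then the solutions $M(t)$ of \eqref{con} and $\tilde M(t)$ of \eqref{exp} have the same finite maximal interval $[0,T^*)$, and they are strictly convex and polar to each other. The $M(t)$ shrink to a point $x_0$, and the $\tilde M(t)$ tend to the boundary of the hemisphere $\mathcal H(-x_0)$.

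Let $\Theta(t)$ be the radius of the spherical solution of \eqref{con} that vanishes at time $T^*$. For $t$ near $T^*$ write $M(t)$ and $\tilde M(t)$ as graphs of $u$ and $u^*$ in geodesic polar coordinates around $x_0$ and $-x_0$. Then there is $\de>0$ such that, for every $m\in\mathbb N$,
\begin{equation}\label{conv}
\big|u\Theta^{-1}-1\big|_{m,\Ss^n}+\big|(\tfrac\pi2-u^*)\Theta^{-1}-1\big|_{m,\Ss^n}\le c_m\Theta^\de .
\end{equation}
\end{thm}

Condition (c) includes $H^p$ for $1<p\le1+\frac2n$ and $|A|^p$ for $1<p\le1+\frac2{\sqrt n}$. Condition (b) holds whenever $1<p\le1+\frac23\lam$. It also allows arbitrarily high homogeneity: the power mean of order $r>0$ has $\lam=n^{-1/r}$, so it satisfies (b) if $r\ge2p\log n$.

For $p=1$ the Euclidean theory goes back to Huisken \cite{H} and Andrews \cite{A94,A07}; for the sphere see also McCoy \cite{M} and Wei \cite{W}. For $p>1$ and general speeds, roundness has been known under a pinching condition on $M_0$, by work of Schulze \cite{S}, Andrews and McCoy \cite{AM}, and Li and Lv \cite{LL}. Without such a condition, the known results concern four situations:
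\begin{itemize}
\item surfaces, for instance \cite{A99}, \cite[Appendix]{S} and \cite{HLWZ};
\item axially symmetric hypersurfaces \cite{LWW};
\item powers of the Gau{\ss} curvature, see \cite{AGN,BCD} for $\R^{n+1}$ and \cite{CH} for space forms;
\item the speeds $\sigma_k$, $2\le k\le n-1$, in $\R^{n+1}$, treated recently by Luo, Wei, Zhang and Zhou \cite{LWZZ}.
\end{itemize}
Li, Wang and Wu \cite[Questions 1 and 2]{LWW} asked whether, for given $k$, some $\alpha>\frac1k$ makes all strictly convex solutions of the $\sigma_k^\alpha$-flow round, in $\R^{n+1}$ and in $\Ss^{n+1}$. Together with \cite{CH,LWZZ}, Theorem~\ref{main} and Remark~\ref{euclid} answer both questions affirmatively for all $k$ and $n$. To our knowledge the case $k=1$ was open in both spaces for every $n\ge3$.

The main new step is an upper bound for
\[
F^p\big(\ka_1^{-1}-F^{-1}\big),
\]
where $\ka_1$ is the smallest principal curvature. For $p=1$ this is the estimate for $\ka_1/F$ in \cite{A07,AMZ}. Related quantities are the speed times the difference of the principal radii \cite{A99,S,LWW}, and the function $F^p/\ka_1-c|x|^2$ used for self-similar solutions in \cite{BCD,GLW}. In case (d) the entropy, the algebraic inequality behind it and the use of its dissipation are due to \cite{LWZZ}; we add a weight that compensates for the curvature of the sphere. Case (a) combines the estimates of \cite{G} with a strong maximum principle argument in the spirit of \cite{A94,A07}.

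\begin{rem}\label{euclid}
In cases (b) and (c) the assertions about \eqref{con} hold in $\R^{n+1}$ too. The proof is the same with $K_N=0$, with $\chi_y=\langle x-y,\nu\rangle$ and $\omega_y=1$ in \eqref{chi}, and with the identity in place of the central projection.
\end{rem}

\begin{rem}
One would like to have the theorem for all $p\ge1$ whenever $\tilde F$ is concave and vanishes on $\partial\Gamma_+$. For $p>1$ this boundary condition is essentially necessary for smoothness \cite{AMZ}. We do not prove that statement, not even for $F=\frac1nH$. Remark~\ref{limit} shows where our estimate stops.
\end{rem}

\section{Definitions and notations}

We regard $\Ss^{n+1}$ as a subset of $\R^{n+2}$ and write $K_N=1$ for its curvature. A strictly convex hypersurface $M$ has exterior normal $\nu$, metric $g_{ij}$, second fundamental form $h_{ij}$, principal curvatures $0<\ka_1\le\dots\le\ka_n$ and principal radii $r_i=\ka_i^{-1}$. It bounds a convex body $\hat M$ in an open hemisphere, with inradius $\rho_-$ and circumradius $\rho_+$. Lower indices on functions denote covariant derivatives. Pointwise computations are done in an orthonormal frame with $h_{ij}=\ka_i\de_{ij}$. Positive constants $c$ depend only on $F$, $p$ and $M_0$.

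Put $\Phi=F^p$. Let $\Phi^{ij}$ and $\Phi''$ be its first and second derivatives with respect to $h_{ij}$, and set
\[
\cL=\partial_t-\Phi^{ij}\nabla_i\nabla_j,\qquad \cA=\Phi^{ij}h_{il}h^l_j,\qquad \cT=\Phi^{ij}g_{ij}.
\]
Along \eqref{con} the area element satisfies $\partial_td\mu=-\Phi H\,d\mu$, and by \cite[Section 2]{G}
\begin{align}
\cL\Phi&=(\cA+K_N\cT)\Phi,\label{evPhi}\\
\cL h_i^j&=\cA h_i^j-(p-1)\Phi h_i^lh_l^j+\Phi''(\nabla_ih,\nabla^jh)+K_N\{(p+1)\Phi\de_i^j-\cT h_i^j\}.\label{evh}
\end{align}
For $y\in\Ss^{n+1}$ let $\chi_y=-\langle y,\nu\rangle$ and $\omega_y=\langle y,x\rangle$. The relations $x_{ij}=-g_{ij}x-h_{ij}\nu$, $\nu_i=h_i^lx_l$ and $\dot\nu=\nabla\Phi+\Phi x$ give
\begin{gather}
\cL\chi_y=\cA\chi_y-(p+1)\Phi\omega_y,\label{chi}\\
\dot\omega_y=\Phi\chi_y,\qquad \Phi^{ij}(\omega_y)_{ij}=p\Phi\chi_y-\cT\omega_y.\label{omega}
\end{gather}

The next lemma is \cite[Lemma 5]{BCD}. Its proof uses only that the tensor $h_{ij}-\psi g_{ij}$ is nonnegative, so the ambient space plays no role.

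\begin{lem}\label{bcd}
Let $\psi\le\ka_1$ be smooth, with equality at a point where $\ka_1$ has multiplicity $d$. At that point $h_{jl;i}=\psi_i\de_{jl}$ for $j,l\le d$, and for each $i$
\[
\psi_{ii}\le h_{11;ii}-2\sum_{l>d}\frac{h_{1l;i}^2}{\ka_l-\ka_1}.
\]
\end{lem}

\section{Curvature functions}

The weights $\theta_i=F^{ii}\ka_i/F$ are positive and add up to $1$, and $\Phi^{ii}\ka_i=p\Phi\theta_i$. The concavity of $\tilde F$ implies, see \cite{A07} and \cite[Section 2]{AMZ},
\begin{equation}\label{ic1}
\sum_i\theta_i\ka_i\ge F,\qquad\text{i.e.,}\qquad\cA\ge p\Phi F,
\end{equation}
and $F''(B,B)+2\sum_{i,l}F^{ii}r_lB_{il}^2\ge2F^{-1}(F^{ij}B_{ij})^2$ for all symmetric $B$. In terms of $\Phi$ the latter reads
\begin{equation}\label{ic2}
\Phi''(B,B)+2\sum_{i,l}\Phi^{ii}r_lB_{il}^2\ge(1+\tfrac1p)\Phi^{-1}(\Phi^{ij}B_{ij})^2.
\end{equation}

\begin{lem}\label{alg}
Let $\beta=\ka_1/F$. Then
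\[
\lam\ka_n\le F,\qquad \sum_i\theta_i\frac{\ka_1}{\ka_i}\le1-\lam(1-\beta),\qquad \theta_1(1-\lam\beta)\le1-\lam .
\]
If $F$ is convex, then also $\theta_1\le\beta/n$.
\end{lem}

\begin{proof}
The first inequality follows from monotonicity and homogeneity. Combining it with \eqref{ic1} we get
\begin{gather*}
1-\sum_i\theta_i\frac{\ka_1}{\ka_i}\ge\frac\lam F\sum_i\theta_i(\ka_i-\ka_1)\ge\lam(1-\beta),\\
1-\theta_1\ge\frac\lam F\sum_{i>1}\theta_i\ka_i\ge\lam(1-\theta_1\beta).
\end{gather*}
A convex $F$ satisfies $F^{11}\le F^{ii}$ and $\sum_iF^{ii}\le F(1,\dots,1)$, so that $F^{11}\le\frac1n$.
\end{proof}

In case (d) we need the following result of Luo, Wei, Zhang and Zhou \cite[Proposition 3.1]{LWZZ}.

\begin{lem}\label{codazzi}
Let $1\le k<n$ and $\Psi(B)=E_k(B^{-1})$ for positive definite $B$. Every totally symmetric tensor $T_{ijl}$, with slices $T_m=(T_{mij})$, satisfies
\[
\sum_m\Psi''(T_m,T_m)\ge-\frac2{\tr B}\,\Psi^{ij}\tr T_i\,\tr T_j+\Psi^{-1}\sum_m(\Psi^{ij}T_{mij})^2 .
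\]
\end{lem}

We apply it with $\Phi=E_k$, $B=h^{-1}$ and $T_{ijl}=-r_ir_jr_lh_{ij;l}$, which is totally symmetric by the Codazzi equation. Put $R=\frac1n\sum_ir_i$. Then $\Psi^{ii}=-\Phi^{ii}\ka_i^2$, $\tr T_i=nr_iR_i$ and $\Psi^{ij}T_{mij}=r_m\Phi_m$, and the chain rule yields
\begin{equation}\label{cod}
\begin{aligned}
&\sum_mr_m^2\Big\{\Phi''(\nabla_mh,\nabla_mh)+2\sum_{i,l}\Phi^{ii}r_lh_{il;m}^2\Big\}\\
&\qquad\qquad\ge\frac{2n}R\Phi^{ij}R_iR_j+\Phi^{-1}\sum_mr_m^2\Phi_m^2 .
\end{aligned}
\end{equation}

\section{Polar sets and dual flows}\label{polar}

The polar set of $M$ is the image of the map $\nu$. By \cite[Section 4]{G}, applied to the function $r\mapsto r^p$, the polar sets of a strictly convex solution of \eqref{con} solve \eqref{exp} up to reparametrization, and conversely. It therefore suffices to study \eqref{con}.

As in \cite{W,CH} we use the central projection. Suppose $\hat M\subset\mathcal H(e)$, and let $s$ be the support function of the projection of $\hat M$ to $e^\perp=\R^{n+1}$. Denote by $\sigma$ and $D$ the metric and connection of $\Ss^n$. The projected hypersurface is $Y=sz+Ds$, $z\in\Ss^n$, and its principal radii are the eigenvalues of $S=D^2s+s\sigma$. We have
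\begin{equation}\label{proj}
x=\frac{e+Y}{\sqrt{1+|Y|^2}},\qquad \nu=\frac{z-se}{\sqrt{1+s^2}},
\end{equation}
and differentiation gives
\[
h_{ij}=\frac{S_{ij}}{\sqrt{(1+|Y|^2)(1+s^2)}},\qquad
\langle\nu_i,\nu_j\rangle=\frac1{1+s^2}\Big(\sigma_{ij}+\frac{s_is_j}{1+s^2}\Big).
\]
The $r_i$ are the eigenvalues of the first form with respect to the second. Hence they are the eigenvalues of $CSC$, where $C=C(s,Ds)$ is a smooth positive definite matrix with $C=I+O(|Y|^2)$. The flow \eqref{con} becomes
\begin{equation}\label{scalar}
\dot s=-\sqrt{(1+|Y|^2)(1+s^2)}\;\tilde F(CSC)^{-p}.
\end{equation}
The right-hand side is concave in $D^2s$. So the Evans--Krylov and Schauder estimates \cite{K} apply whenever $s$ is bounded in $C^1$ and $S$ stays in a compact set of positive definite matrices.

For bounded $|Y|$, the principal radii, area element, third fundamental form, inradius and circumradius of $M$ and of its projection agree up to factors $1+O(|Y|^2)$.

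\section{First estimates}

Let $M(t)$, $0\le t<T^*$, be the maximal smooth strictly convex solution of \eqref{con}.

\begin{lem}\label{touch}
Let $\psi$ be a smooth function with $\psi\le\ka_1$ for $t\le t_0$, and with equality at some point of $M(t_0)$, $t_0>0$. Let $d$ be the multiplicity of $\ka_1$ there. Then, at that point,
\begin{align*}
\cL\psi&\ge\cA\ka_1-(p-1)\Phi\ka_1^2+K_N\{(p+1)\Phi-\cT\ka_1\}\\
&\quad+(1+\tfrac1p)\frac{\Phi_1^2}\Phi-2\Phi^{11}\frac{\psi_1^2}{\ka_1}+2\sum_{l>d}\frac{\Phi^{ll}\psi_l^2}{\ka_l-\ka_1}.
\end{align*}
If $d\ge2$, then $\psi_1=\dots=\psi_d=0$.
\end{lem}

\begin{proof}
Put $B_{ij}=h_{ij;1}$. Lemma~\ref{bcd} and the Codazzi equation give $B_{1l}=\psi_l$ for all $l$, and $B_{il}=h_{1i;l}=0$ for $2\le i\le d$ and all $l$. If $d\ge2$, it follows that $\psi_i=B_{i1}=0$ for $2\le i\le d$ and that $\psi_1=B_{22}=0$.

Since $\dot\psi\ge\dot h^1_1$, Lemma~\ref{bcd} also shows
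\[
\cL\psi\ge\cL h^1_1+2\sum_{l>d}\frac{\Phi^{11}\psi_l^2}{\ka_l-\ka_1}+2\sum_{i,l>d}\frac{\Phi^{ii}B_{il}^2}{\ka_l-\ka_1}.
\]
Let $B'$ be obtained from $B$ by deleting the entries $B_{1l}$ and $B_{l1}$, $l>d$. The formula for the second derivative of a symmetric function \cite[Theorem 5.1]{A07} gives
\[
\Phi''(B,B)=\Phi''(B',B')+2\sum_{l>d}\frac{\Phi^{ll}-\Phi^{11}}{\ka_l-\ka_1}\psi_l^2,
\]
while \eqref{ic2} gives
\[
\Phi''(B',B')\ge(1+\tfrac1p)\frac{\Phi_1^2}\Phi-2\Phi^{11}\frac{\psi_1^2}{\ka_1}-2\sum_{i,l>d}\frac{\Phi^{ii}B_{il}^2}{\ka_l}.
\]
Insert these relations in \eqref{evh} and use $(\ka_l-\ka_1)^{-1}>\ka_l^{-1}$.
\end{proof}

\begin{cor}\label{lower}
We have $F\ge\ka_1\ge\min_{M_0}\ka_1>0$ during the evolution.
\end{cor}

\begin{proof}
Let $\psi$ be a positive constant below $\min_{M_0}\ka_1$. Since $\cA\ge p\Phi\ka_1$ and $\cT\ka_1\le p\Phi$, a first contact would give $0\ge\Phi\ka_1^2$, which is impossible.
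\end{proof}

We come to the main estimate.

\begin{thm}\label{pinch}
In cases {\upshape(b)} and {\upshape(c)} we have
\begin{equation}\label{pinchest}
\frac F{\ka_1}\le1+cF^{1-p}\qquad\forall\,t\in[0,T^*).
\end{equation}
\end{thm}

\begin{proof}
Put $\ga=1-\frac1p\in(0,1)$ and $a=\ga(3-\ga)<2$. Condition (b) says $a\le2\lam$. In case (c) we have $\ga(1+\ga)=(p-1)(2p-1)p^{-2}\le p-1\le2\lam$. Thus in both cases
\begin{equation}\label{range}
\ga(1+\ga)\le2\lam .
\end{equation}
Fix $c_0>\max_{M_0}\Phi/\ka_1$ and $\e>0$, and define
\[
\psi=\frac\Phi{c_0+\e t+\Phi^\ga}.
\]
Initially $\psi<\ka_1$. We show that this inequality persists; letting $\e\to0$ then gives \eqref{pinchest}.

Suppose there is a first point of contact. There $\beta=\ka_1/F=\Phi^\ga/(c_0+\e t+\Phi^\ga)$ lies in $(0,1)$. Regard $\psi$ as a function of $(\Phi,t)$ and denote $\Phi$-derivatives by primes. Then
\[
\Phi\psi'=(1-\ga\beta)\ka_1,\qquad \Phi^2\psi''=-\ga\beta(1+\ga-2\ga\beta)\ka_1,\qquad \frac{\partial\psi}{\partial t}<0 .
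\]
Write $\eta_i=\Phi_i/\Phi$, so that $\psi_i=(1-\ga\beta)\ka_1\eta_i$. If $d\ge2$, then $\eta_1=\dots=\eta_d=0$. We compute $\cL\psi$ from \eqref{evPhi} and apply Lemma~\ref{touch}. This gives
\begin{equation}\label{contra}
0>I_0+K_N\Phi J+\Phi\eta_1^2\,I_1+\beta\ka_1\sum_{l>d}\Phi^{ll}\eta_l^2\,I_l,
\end{equation}
where
\begin{align*}
I_0&=\ga\beta\cA\ka_1-(p-1)\Phi\ka_1^2,\\
J&=p+1-p(2-\ga\beta)\sum_i\theta_i\frac{\ka_1}{\ka_i},\\
I_1&=1+\tfrac1p-p\theta_1\{2(1-\ga\beta)^2+\ga\beta(1+\ga-2\ga\beta)\},\\
I_l&=\frac{2F(1-\ga\beta)^2}{\ka_l-\ka_1}+2\ga^2\beta-\ga(1+\ga).
\end{align*}
We claim that all four expressions are nonnegative.

(i) The inequality $I_0\ge0$ follows from \eqref{ic1}, because $p\ga=p-1$ and $\beta F=\ka_1$.

(ii) We have $p(2-\ga\beta)=p+1+(p-1)(1-\beta)$. Hence Lemma~\ref{alg} implies
\[
J\ge(1-\beta)\{\lam(p+1)-(p-1)\}.
\]
This is nonnegative, since $\frac{p-1}{p+1}=\frac\ga{2-\ga}\le\frac12\ga(1+\ga)\le\lam$.

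(iii) The braces in $I_1$ equal $2-a\beta$, and $1+\frac1p=p(2-a)$. Therefore
\[
I_1=p\{2-a-\theta_1(2-a\beta)\}.
\]
In case (b) we have $\lam\ge\frac a2$, and Lemma~\ref{alg} gives
\[
\theta_1\le\frac{1-\lam}{1-\lam\beta}\le\frac{2-a}{2-a\beta}.
\]
In case (c) we have $\theta_1\le\frac\beta2$, and $p\le3$ implies $a\le\frac{14}9$. If $a\le1$, then $\beta(2-a\beta)\le2-a$. If $1\le a\le\frac{14}9$, then $\beta(2-a\beta)\le a^{-1}\le2(2-a)$. So $I_1\ge0$ in every case.

(iv) By Lemma~\ref{alg}, $F/(\ka_l-\ka_1)\ge\lam/(1-\lam\beta)$. The identity
\[
\frac{\lam(1-\ga\beta)^2}{1-\lam\beta}+\ga^2\beta=\lam+\frac{\beta(\ga-\lam)^2}{1-\lam\beta}
\]
and \eqref{range} then yield $I_l\ge2\lam-\ga(1+\ga)\ge0$.

This contradicts \eqref{contra}.
\end{proof}

\begin{cor}\label{ratio}
In cases {\upshape(b)} and {\upshape(c)} we have $\ka_n\le c\ka_1$. Moreover, for every $\e>0$ there is $c_\e$ such that $\ka_n\le(1+\e)\ka_1$ at all points where $\ka_1\ge c_\e$.
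\end{cor}

\begin{proof}
The first claim follows from \eqref{pinchest}, Corollary~\ref{lower} and $\lam\ka_n\le F$. Thus $\ka/\ka_1$ stays in $[1,c]^n$. On this compact set $F$ takes the value $1$ only at $(1,\dots,1)$, and $F(\ka/\ka_1)\le1+c\ka_1^{1-p}$.
\end{proof}

\begin{rem}\label{limit}
As $\ka\to(0,\dots,0,1)$, the coefficient $I_n$ tends to $2\lam-\ga(1+\ga)$. Hence \eqref{range} cannot be relaxed in this proof, and for $F=\frac1nH$ the length of the interval it produces has order $\frac1n$.
\end{rem}

\section{Contracting flows: Convergence to a point}

In case (a) the flow shrinks to a point by \cite{G}. We treat the remaining cases by standard arguments, compare \cite{AMZ,LL}. Comparison with spheres shows that $T^*$ is finite. The first lemma uses Tso's test function \cite{T}.

\begin{lem}\label{tso}
We have $\Phi\le c\rho_+(t)\rho_-(t)^{-p-1}$ on $M(t)$.
\end{lem}

\begin{proof}
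Fix $t_1$, let $y$ be the center of an inball of $\hat M(t_1)$, and put $\de=\frac12\sin\rho_-(t_1)$. Since the bodies decrease, $2\de\le\chi_y\le1$ for $t\le t_1$. Consider the maximum of $\Phi/(\chi_y-\de)$ over $0\le t\le t_1$. If it is attained at $t=0$, it is at most $c\de^{-1}$. Otherwise \eqref{evPhi} and \eqref{chi} give, at the maximum point,
\[
0\le K_N\cT(\chi_y-\de)+(p+1)\Phi-\de\cA\le\Phi(c-p\de F).
\]
Here we used \eqref{ic1} and $\cT\le p\Phi/\ka_1\le c\Phi$. In either case $\Phi/(\chi_y-\de)\le c\de^{-p-1}$. Finally, $\chi_y\le2\rho_+(t_1)$ on $M(t_1)$.
\end{proof}

\begin{thm}
The bodies $\hat M(t)$ shrink to a point $x_0$ as $t\to T^*$.
\end{thm}

\begin{proof}
In cases (b)--(d) we have $F(1,\dots,1,\ka_n)\to\infty$ as $\ka_n\to\infty$. Project centrally from a hemisphere containing $\hat M_0$. If $\rho_-$ stayed bounded from below, Corollary~\ref{lower} and Lemma~\ref{tso} would bound all $\ka_i$ from above and below. Then \eqref{scalar} could be continued beyond $T^*$. Hence $\rho_-\to0$.

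By Corollary~\ref{lower} the principal radii of the projected bodies are bounded by a constant $c$. By Blaschke's rolling theorem \cite[Section 3.2]{Sch}, each of these bodies is an intersection of balls of radius $c$. If they had two points in common, they would all contain the intersection of all balls of radius $c$ containing these two points. That set has interior points, contradicting $\rho_-\to0$.
\end{proof}

The function $\Theta$ solves $\dot\Theta=-\cot^p\Theta$, so $T^*-t\sim\Theta^{p+1}/(p+1)$. Comparison with the inscribed and circumscribed spheres gives
\begin{equation}\label{Theta}
\rho_-(t)\le\Theta(t)\le\rho_+(t).
\end{equation}

\section{The rescaled flow}

From now on $t$ is close to $T^*$, and we project with $e=x_0$. Put
\[
\tau=-\log\Theta,\qquad w=s\Theta^{-1}.
\]
Since $dt/d\tau=\Theta\tan^p\Theta$, equation \eqref{scalar} turns into
\begin{equation}\label{resc}
\frac{\partial w}{\partial\tau}=w-\Big(\frac{\tan\Theta}\Theta\Big)^p\sqrt{(1+|Y|^2)(1+s^2)}\;\tilde F\big(C(D^2w+w\sigma)C\big)^{-p}.
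\end{equation}
We shall prove in each of the four cases that
\begin{equation}\label{round}
\lim_{t\to T^*}\rho_+(t)/\rho_-(t)=1 .
\end{equation}

\begin{lem}
The relation \eqref{round} holds in case {\upshape(a)}.
\end{lem}

\begin{proof}
By \cite[Theorem 1.1 and Section 7]{G}, the function $(\frac\pi2-u^*)\Theta^{-1}$ is bounded in $C^\infty(\Ss^n)$ and $c^{-1}\le\Theta\ka_i\le c$. By \eqref{proj} we have $s=\tan(\frac\pi2-u^*)$. Hence, for any sequence $\tau_j\to\infty$, a subsequence of $w(\cdot,\tau_j+\cdot)$ converges smoothly to a rescaled, strictly convex solution of the Euclidean flow.

By \eqref{evPhi} and \eqref{evh}, the scale invariant function $f=|A|^2F^{-2}$ satisfies
\begin{align*}
\cL f&=2F^{-1}F^{ij}F_if_j-2F^{ij}\big\langle\nabla_i(h/F),\nabla_j(h/F)\big\rangle\\
&\quad+2F^{-2}h^{ij}F''(\nabla_ih,\nabla_jh)+4K_NF^{-2}(FH-\cT|A|^2).
\end{align*}
Concavity gives $F\le\frac1nH$ and $\cT\ge1$, so the last three terms are nonpositive. Thus $\max f$ is nonincreasing, and it is constant in time on the limit flow. The strong maximum principle then implies $\nabla(h/F)=0$ on the limit. The Codazzi equation gives $\ka_iF_j=0$ for $i\ne j$, so $\nabla h=0$, and every limit hypersurface is a sphere.
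\end{proof}

In cases (b) and (c) we argue in the spirit of \cite[Section 3]{AM}.

\begin{lem}
The relation \eqref{round} holds in cases {\upshape(b)} and {\upshape(c)}.
\end{lem}

\begin{proof}
Let $S^\circ$ be the trace-free part of $S$, and let $\e>0$. By Corollary~\ref{ratio} and Section~\ref{polar}, the eigenvalues of $S$ have bounded ratios. For $t$ near $T^*$ they also satisfy $|S^\circ|\le\e\tr S$ wherever $\tr S$ is below a constant depending on $\e$. Consequently
\[
|S^\circ|\le\e\tr S+c_\e\det S .
\]
Now $\int_{\Ss^n}\tr S\le c\rho_+$. The integral of $\det S$ is the area of the projected hypersurface, which is at most $c\rho_+^n$. As $n\ge2$, we conclude that $\rho_+^{-1}S^\circ\to0$ in $L^1(\Ss^n)$.

The functions $s/\rho_+$ are precompact in $C^0$, and any limit $s_\infty$ satisfies $(D^2s_\infty)^\circ=0$ in the sense of distributions. Taking the divergence shows that $\Delta s_\infty+ns_\infty$ is constant. So $s_\infty$ is the support function of a ball, and its radius is $1$.
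\end{proof}

We turn to case (d), where $\Phi=E_k$ and $p=k$. Define
\[
q=\frac{n-k}{k-1},\qquad Z=\Phi R,\qquad W=Z^q\Phi .
\]
In $\R^{n+1}$ the integral $\int W$ is the entropy of \cite{LWZZ}. The following lemma is a variant of the inradius estimate in that paper.

\begin{lem}\label{ecc}
A closed strictly convex hypersurface in $\R^{n+1}$ satisfies
\[
(\rho_+/\rho_-)^q\le c(n)\int W\,d\mu .
\]
\end{lem}

\begin{proof}
Let $a_1\le\dots\le a_{n+1}$ be the semiaxes of the John ellipsoid, and put $V=a_{k+2}\cdots a_{n+1}$. The monotonicity of the intrinsic volumes gives $V\le c\int E_k$. Since $R^{-1}\le n\ka_1$, H\"older's inequality yields
\[
V^{q+1}\le c\Big(\int W\Big)\Big(\int\ka_1\Big)^q .
\]
Slice the hypersurface by the planes parallel to the plane $P$ of the two longest axes. Let $\nu_P$ be the projection of $\nu$ to $P$. Each slice has total curvature $2\pi$, and its curvature is at least $\ka_1/|\nu_P|$. The Jacobian of the projection to $P^\perp$ is $|\nu_P|$, so the coarea formula gives
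\[
\int\ka_1\le c\,a_1\cdots a_{n-1}\le c\,a_1\,V^{1/q}\,\frac V{a_{n+1}}.
\]
Here we used $a_2\cdots a_k\le V^{1/q}$ and $a_{k+1}\cdots a_{n-1}\le V/a_{n+1}$. Hence $(a_{n+1}/a_1)^q\le c\int W$.
\end{proof}

\begin{lem}\label{entropy}
In case {\upshape(d)} let $\omega=\omega_{x_0}$ and $N=k(2q+1)$. For $t$ near $T^*$,
\[
\frac d{dt}\int_{M(t)}W\omega^{-N}\,d\mu\le-c^{-1}\int_{\Ss^n}F^{1-k}|D\Phi|^2 .
\]
\end{lem}

\begin{proof}
Write $\zeta=\nabla\log Z$, $\eta=\nabla\log\Phi$, $\xi=\nabla\log\omega$ and $(\zeta,\eta)=\Phi^{ij}\zeta_i\eta_j$, and put
\[
Q=\frac\Phi{nR}\sum_mr_m^2\eta_m^2 .
\]
We apply \eqref{evh} to the trace of $h^{-1}$. The resulting gradient terms are minus the left-hand side of \eqref{cod}. Since $\sum_ir_i^2\ge nR^2$, we get
\[
\cL R\le-\cA R+(k-1)\Phi-\frac2R\Phi^{ij}R_iR_j-RQ+\cT R-(k+1)\Phi R^2 .
\]
Together with \eqref{evPhi} this gives
\begin{equation}\label{evZ}
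\cL\log Z\le(k-1)\frac\Phi R-(\zeta,\zeta)+2(\zeta,\eta)-Q+2\cT-(k+1)Z .
\end{equation}
We have $\cA-\Phi H=-(n-k)E_{k+1}$, while Newton's inequalities show
\[
q(k-1)\frac\Phi R=(n-k)\frac{E_kE_n}{E_{n-1}}\le(n-k)E_{k+1}.
\]
The mixed terms $(\zeta,\eta)$ cancel in the equation for $W$, and we obtain
\begin{equation}\label{evW}
W^{-1}\cL W-\Phi H\le-q(q+1)(\zeta,\zeta)-qQ+(2q+1)\cT-q(k+1)Z .
\end{equation}

Let $G=\omega^{-N}$. The tensor $\Phi^{ij}$ is divergence free, so the integral $\int G\Phi^{ij}W_{ij}$ equals both $\int W\Phi^{ij}G_{ij}$ and $N\int WG\,(q\zeta+\eta,\xi)$. We use the first expression with weight $-\frac1k$ and the second with weight $1+\frac1k$. By \eqref{omega},
\[
G^{-1}\big(\dot G-\tfrac1k\Phi^{ij}G_{ij}\big)=-\tfrac Nk\cT-\tfrac{N(N+1)}k(\xi,\xi)\le-(2q+1)\cT .
\]
This cancels the term $(2q+1)\cT$ in \eqref{evW}. Therefore
\[
\frac d{dt}\int WG\le\int WG\,\big\{-q(q+1)(\zeta,\zeta)-qQ-q(k+1)Z+c\,|(q\zeta+\eta,\xi)|\big\}.
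\]
For $\Phi=E_k$ we have $\Phi^{ii}\le\Phi r_i$. Hence $(\xi,\xi)\le nZ|\xi|^2$ and $|(\eta,\xi)|\le(nZQ)^{1/2}|\xi|$. Moreover, $|\xi|\le\tan\dist(x,x_0)$ tends to $0$ uniformly. So for $t$ near $T^*$ the braces are at most $-\frac q2Q$.

Finally, the third fundamental form has volume element $E_n\,d\mu$, and $\sum_mr_m^2\Phi_m^2$ is the squared norm of $d\Phi$ with respect to it. Using $R=E_{n-1}/E_n$, $R\ge F^{-1}$ and $E_{n-1}\le F^{n-1}$, we find
\[
nWQ\,d\mu=\frac{Z^q}{E_{n-1}}\Big(\sum_mr_m^2\Phi_m^2\Big)E_n\,d\mu\ge F^{1-k}\Big(\sum_mr_m^2\Phi_m^2\Big)E_n\,d\mu .
\]
The third fundamental form is uniformly equivalent to $\sigma$, which completes the proof.
\end{proof}

\begin{lem}
The relation \eqref{round} holds in case {\upshape(d)}.
\end{lem}

\begin{proof}
By Lemma~\ref{entropy} and Section~\ref{polar}, the entropy of the projected hypersurfaces is bounded. Lemma~\ref{ecc} and \eqref{Theta} then show that $\rho_\pm$ are comparable to $\Theta$. By Lemma~\ref{tso}, the function $\varphi=\Theta^k\Phi$ is bounded. Hence $F^{1-k}\ge c^{-1}\Theta^{k-1}$, and integrating the inequality of Lemma~\ref{entropy} gives
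\[
\int^\infty\|D\varphi\|^2_{L^2(\Ss^n)}\,d\tau<\infty .
\]
Since $s\to0$ as $t\to T^*$, equation \eqref{scalar} implies
\[
w(z,\tau)=\int_\tau^\infty e^{\tau-\tau'}\varphi(z,\tau')\,d\tau'+O(e^{-2\tau}).
\]
By the Poincar\'e inequality, the $L^2$-distance between $w$ and its mean value tends to $0$. The functions $w$ are bounded support functions, hence uniformly Lipschitz. So their oscillation tends to $0$. As $\rho_+\ge\Theta$, this proves \eqref{round}.
\end{proof}

\begin{cor}\label{c0}
In all four cases $w\to1$ uniformly.
\end{cor}

\begin{proof}
By \eqref{round} and \eqref{Theta}, $M(t)$ lies between two spheres with a common center $y(t)$ and radii $(1\pm o(1))\Theta(t)$. Let both spheres flow. When the inner one vanishes, the outer one has radius $o(\Theta(t))$ and still encloses $x_0$. Thus $\dist(x_0,y(t))=o(\Theta(t))$.
\end{proof}

\section{Convergence to a sphere}

For $p>1$ the equation degenerates where the speed is small, so we first bound the speed from below. We use a spherical version of an argument from \cite{AMZ}.

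\begin{lem}\label{speed}
For $t$ near $T^*$ we have $c^{-1}\le\Theta F\le c$.
\end{lem}

\begin{proof}
The upper bound follows from Lemma~\ref{tso} and Corollary~\ref{c0}. For $y\in\hat M(t_0)$, the function $v=\chi_y+(p+1)(t-t_0)\Phi$ is nonnegative at time $t_0$. By \eqref{evPhi}, \eqref{chi} and $\omega_y\le1$, it satisfies $\cL v\ge\cA v$ for $t\ge t_0$. Hence it stays nonnegative.

Given $t$, put $\Theta=\Theta(t)$ and choose $t_0$ with $\Theta(t_0)=4\Theta$. Corollary~\ref{c0} gives
\[
\hat M(t)\subset B_{2\Theta}(x_0),\qquad B_{3\Theta}(x_0)\subset\hat M(t_0).
\]
For a point of $M(t)$ with normal $\nu$, let $y$ lie at distance $3\Theta$ from $x_0$ on the geodesic towards $\nu$. Then $-\chi_y\ge\sin\Theta$ at that point, so $(p+1)(t-t_0)\Phi\ge\sin\Theta$. Since $t-t_0\le c\Theta^{p+1}$, the lower bound follows.
\end{proof}

\begin{lem}\label{curv}
For $t$ near $T^*$ we have $c^{-1}\le\Theta\ka_i\le c$.
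\end{lem}

\begin{proof}
Case (a) is contained in \cite{G}. Cases (b) and (c) follow from Lemma~\ref{speed} and Corollary~\ref{ratio}.

In case (d), Corollary~\ref{lower} gives $\cT\le nZ\le c\Phi$. So \eqref{evZ} implies
\[
\frac d{dt}\max Z\le c\max\Phi^2\le c\Theta^{-2k}
\]
almost everywhere. Integrating, we get $Z\le c\Theta^{1-k}$, and then $R\le c\Theta$ by Lemma~\ref{speed}. This bounds $\Theta\ka_1$ from below. The upper bound now follows from $E_k\ge c^{-1}\ka_n\ka_1^{k-1}$.
\end{proof}

\begin{thm}\label{expo}
There is $\de>0$ such that $|w-1|_{m,\Ss^n}\le c_me^{-\de\tau}$ for all $m$ and all large $\tau$.
\end{thm}

\begin{proof}
By Lemma~\ref{curv}, equation \eqref{resc} is uniformly parabolic, and it is concave in $D^2w$. Hence $w$ is bounded in every $C^m(\Ss^n)$. The function $v=w-1$ tends to $0$ and satisfies
\[
\frac{\partial v}{\partial\tau}=Lv+f,\qquad L=\tfrac pn(\Delta+n)+1,\qquad |f|\le c|v|_{2,\Ss^n}^2+ce^{-2\tau}.
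\]
Let $\|\cdot\|$ be the $L^2$-norm. Interpolation gives $\|f\|\le c\|v\|^{3/2}+ce^{-2\tau}$.

On the spherical harmonics of degree $0$ and $1$, the eigenvalues of $L$ are $p+1$ and $1$. All its other eigenvalues are at most $1-p\frac{n+2}n\le-\frac2n$. Split $v=v_++v_-$ accordingly, and put
\[
\alpha_+=\|v_+\|,\qquad \alpha_-=\|v_-\|+e^{-\tau/n},\qquad \e=\tfrac1{8n}.
\]
For almost all large $\tau$ we have
\[
\alpha_+'\ge\alpha_+-\e(\alpha_++\alpha_-),\qquad \alpha_-'\le-\tfrac1n\alpha_-+\e(\alpha_++\alpha_-).
\]
If $\alpha_+-\alpha_-$ were positive at some large time, it would increase from then on, although it tends to $0$. Thus $\alpha_+\le\alpha_-$, and so $\alpha_-'\le-\frac1{2n}\alpha_-$. This gives exponential decay of $\|v\|$. Interpolation yields $|v|_{m,\Ss^n}\le c_m\|v\|^{1/2}$, which finishes the proof.
\end{proof}

The graph function $u$ is determined by $\tan u(Y/|Y|)=|Y|$. By Theorem~\ref{expo}, the map $\Theta^{-1}Y=wz+Dw$ converges to the identity of $\Ss^n$ in every $C^m$, at the rate $\Theta^\de$. This proves the estimate for $u$ in \eqref{conv}.

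\section{Inverse curvature flows}

By Section~\ref{polar}, the polar sets $\tilde M(t)$ solve \eqref{exp} on $[0,T^*)$. Formula \eqref{proj} shows that the point of $\tilde M(t)$ in the direction $z$ has distance
\[
u^*(z)=\tfrac\pi2-\arctan s(z)
\]
from $-x_0$. Since $s>0$ and $s\to0$, the hypersurfaces $\tilde M(t)$ lie in $\mathcal H(-x_0)$ and tend to its boundary. In particular, $[0,T^*)$ is the maximal interval for \eqref{exp}. Moreover,
\[
(\tfrac\pi2-u^*)\Theta^{-1}=\Theta^{-1}\arctan(\Theta w),
\]
so Theorem~\ref{expo} gives the estimate for $u^*$ in \eqref{conv}. The proof of Theorem~\ref{main} is complete.

\end{document}
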